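\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Cr}{C^{*}_{r}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\G}{\mathcal{G}}

\begin{document}
\title{On the Operator Algebras of Locally Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced $C^{*}$-algebras of countable non-abelian locally free groups are classified by the abelianizations of the groups, and that all of their von Neumann algebras are isomorphic to $L(\mathbb{F}_{2})$. The main step concerns a non-abelian finitely generated subgroup $\Lambda$ of a free group $F$ of finite rank. We prove that the inclusion $L(\Lambda)\subset L(F)$ is a pointwise limit of isomorphisms if and only if $\Lambda$ is contained in no subgroup of $F$ of smaller rank.
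\end{abstract}
\maketitle

\section{Introduction.}

A group is \emph{locally free} if each of its finitely generated subgroups is free. Such a group can be far from free. For example, take an injective endomorphism of $\mathbb{F}_{2}$ with values in the commutator subgroup. The direct limit of the resulting sequence $\mathbb{F}_{2}\to\mathbb{F}_{2}\to\cdots$ is locally free and perfect, and it is not a free product of two nontrivial groups.

Shlyakhtenko \cite{S1} proved that closed orientable surface groups of genus at least $2$ give free group factors. His proof rests on the subgroup $\langle A,ABA^{-1}B^{-1}\rangle$ of $\mathbb{F}_{2}=\langle A,B\rangle$. Although it has infinite index, its von Neumann algebra can be carried onto $L(\mathbb{F}_{2})$ by an isomorphism that fixes the commutator and hardly moves $A$. OpenAI \cite{OAI} then proved that all free group factors are isomorphic, and Shlyakhtenko \cite{S2} proved that $\Cr(\mathbb{F}_{n})$, $n\geq2$, absorbs a free semicircular element. Limit groups and cyclic amalgams are treated in \cite{Lim}; see also \cite{Van}.

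For $C^{*}$-algebras, $K$-theory distinguishes the free groups from one another \cite{PV}. Following Hirshberg and Phillips \cite{HP}, Elliott, Li and Niu \cite{ELN} classified reduced free products of nuclear UCT algebras, after adjoining a fixed free factor, by their Elliott invariants. Curda, Hua and Slutsky \cite{CHS} used free products with acyclic amenable groups to find non-isomorphic torsion-free groups with the same reduced $C^{*}$-algebra. These results start from a free product decomposition, which a locally free group need not have.

Our main theorem determines both algebras for all non-abelian countable locally free groups. We write $\Gamma_{\ab}$ for the abelianization of $\Gamma$.

\begin{thm}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be countable non-abelian locally free groups. Then:
\begin{enumerate}
\item $\Cr(\Gamma)\cong\Cr(\Gamma')$ if and only if $\Gamma_{\ab}\cong\Gamma'_{\ab}$;
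\item $L(\Gamma)\cong L(\mathbb{F}_{2})$.
\end{enumerate}
\end{thm}
\begin{proof}
By \cite{PV} and continuity of $K$-theory, $K_{1}(\Cr(\Gamma))\cong\Gamma_{\ab}$. This gives one direction of (1). Let $Q$ be the $C^{*}$-algebra of an infinite free semicircular family. If $\Gamma_{\ab}\cong\Gamma'_{\ab}$, parts (iii) and (i) of Theorem \ref{thm:stable} give
\[
\Cr(\Gamma)\cong\Cr(\Gamma)*Q\cong\Cr(\Gamma')*Q\cong\Cr(\Gamma').
\]
Parts (iii) and (ii) give $L(\Gamma)\cong L(\mathbb{F}_{\infty})$. The same applies to $\mathbb{F}_{2}$, so (2) follows.
\end{proof}

\begin{cor}
If $\Gamma$ is a nontrivial countable perfect locally free group, then $\Cr(\Gamma)\cong Q$. If $\Gamma$ is countable and locally free with $\Gamma_{\ab}\cong\mathbb{Z}^{n}$, $n\geq2$, then $\Cr(\Gamma)\cong\Cr(\mathbb{F}_{n})$.
\end{cor}
\begin{proof}
For the first claim use Theorem \ref{thm:stable} with $\Gamma'$ trivial. The second is a case of Theorem \ref{thm:main}.
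\end{proof}

The method also identifies the inclusions of free groups that behave like the one in \cite{S1}. Following Dicks and Ventura \cite{DV}, a finitely generated subgroup $\Lambda$ of a free group $F$ is \emph{compressed} if every subgroup $K$ with $\Lambda\subset K\subset F$ has rank at least that of $\Lambda$.

\begin{thm}\label{thm:subgroups}
Let $F$ be free on $x_{1},\dots,x_{n}$, and let $\Lambda\subset F$ be a subgroup with free basis $w_{1},\dots,w_{k}$, $k\geq2$. The following are equivalent:
\begin{enumerate}
\item $\Lambda$ is compressed in $F$.
\item The inclusion $L(\Lambda)\to L(F)$ is a pointwise $\Vert\cdot\Vert_{2}$-limit of isomorphisms.
\item The inclusion $L(\Lambda)\subset L(F)$ is elementary.
\item If $U_{1},\dots,U_{k}\in U(N)$ are independent and Haar distributed, then
\[
\min_{X\in U(N)^{n}}\ \max_{i}\Vert w_{i}(X)-U_{i}\Vert_{2}\to0
\]
in probability as $N\to\infty$, where $\Vert\cdot\Vert_{2}$ is the normalized Hilbert--Schmidt norm.
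\end{enumerate}
\end{thm}

Every non-abelian subgroup of rank two is compressed. By contrast, a subgroup which is elementary in the sense of group theory must be a free factor \cite{Per}.

We have not been able to settle two broader questions suggested by \cite{S1}: whether every finite-index subfactor of $L(\mathbb{F}_{2})$ is a free group factor, and whether every non-amenable treeable ICC group gives one. Also, the isomorphisms in Theorem \ref{thm:subgroups} need not fix any given element exactly, so that theorem does not contain the free complementation theorem of \cite{S1}.

\subsection{Where the ideas come from.}
Approximating an inclusion by isomorphisms is the strategy of \cite{S1,S2}, and the criteria in \S\ref{sec:criteria} are forms of Elliott's intertwining argument \cite{Ell}. The flows attached to cocycles, and their use to move a long word while almost fixing the generators, are due to OpenAI \cite{OAI}; for exponentiating such vector fields see \cite{Cyc,S2}. In particular, \S\ref{sub:long} adapts the argument of \cite{OAI}, and Theorem \ref{thm:stable}(iii) for free groups is due to \cite{S2}. We include proofs because we need automorphisms of a special form. The essential group-theoretic input is Jaikin-Zapirain's theorem \cite{JZ} that compressed subgroups are $L^{2}$-independent. The new ingredients are the lifting and uniqueness results, Lemmas \ref{lem:lift} and \ref{lem:unique}.

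\subsection{Outline of the construction.}
Choosing subgroups of minimal rank exhibits $\Gamma$ as the union of a chain $F_{1}\subset F_{2}\subset\cdots$ of compressed inclusions. Flows on $F_{n}$ generally do not extend to $\Gamma$. However, $L^{2}$-independence lets us approximate them by flows on $F_{n+1}$. We use this to multiply the generators of $F_{n}$ by fresh Haar unitaries from $Q$. These unitaries can in turn be multiplied by any word that vanishes in homology. Up to automorphisms and small errors, the inclusion $\Cr(F_{n})*Q\subset\Cr(F_{n+1})*Q$ therefore depends only on the induced map of abelianizations. An intertwining argument classifies the limits, and a second one removes $Q$.

\section{Two isomorphism criteria.}\label{sec:criteria}

All $C^{*}$-algebras below are separable and unital, and come with a faithful tracial state $\tau$. Embeddings and automorphisms are unital and preserve $\tau$. They are thus isometric, and they extend to the von Neumann closures $W^{*}(\cdot)$ in the GNS representations. Free products are reduced.

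In this section each algebra $A$ carries a chosen group $\G(A)$ of automorphisms. For embeddings $\phi,\psi:A\to A'$, write $\phi\sim\psi$ if $\psi$ is a point-norm limit of maps $\theta\phi$ with $\theta\in\G(A')$. This is an equivalence relation. We say that $\phi$ has the \emph{lifting property} if $\phi\theta\sim\phi$ for all $\theta\in\G(A)$. It suffices to check this on a symmetric generating set of $\G(A)$. The lifting property is preserved under composition of embeddings.

\begin{prop}\label{prop:compare}
Let $f_{n},g_{n}:A_{n}\to A_{n+1}$ be embeddings. Suppose that $f_{n}\sim g_{n}$ and that $g_{n}$ has the lifting property, for every $n$. Then $\varinjlim(A_{n},f_{n})\cong\varinjlim(A_{n},g_{n})$.
\end{prop}
\begin{proof}
Choose finite sets $R_{n}\subset A_{n}$ whose images in the $g$-limit increase and have dense union. We construct $\theta_{n}\in\G(A_{n})$ and finite sets $S_{n}\subset A_{n}$, starting with $\theta_{1}=\id$. Given $\theta_{n}$, let $S_{n}$ contain $f_{n-1}(S_{n-1})$ and $\theta_{n}^{-1}(R_{n})$. Enlarge it as we go so that the images of the $S_{n}$ have dense union in the $f$-limit. Since $g_{n}\theta_{n}\sim g_{n}\sim f_{n}$, we can choose $\theta_{n+1}$ with
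\[
\Vert\theta_{n+1}f_{n}(s)-g_{n}\theta_{n}(s)\Vert<2^{-n},\qquad s\in S_{n}.
\]
The $\theta_{n}$ then converge to an embedding $\Theta$ of the $f$-limit into the $g$-limit. The image of each element of $R_{n}$ is within $2^{1-n}$ of the range of $\Theta$. This range is closed, so $\Theta$ is onto.
\end{proof}

\begin{prop}\label{prop:absorb}
Let $B_{n}\subset A_{n}$ be increasing sequences of algebras, and let $B\subset A$ be the closures of their unions. Suppose that:
\begin{itemize}
\item each inclusion $A_{n}\subset A_{n+1}$ has the lifting property;
\item for all finite $S\subset B_{n}$, $R\subset A_{n}$ and all $\epsilon>0$, some $\kappa\in\G(A_{n})$ satisfies $\Vert\kappa(s)-s\Vert<\epsilon$ for $s\in S$ and $\operatorname{dist}(r,\kappa(B_{n}))<\epsilon$ for $r\in R$.
\end{itemize}
Then the inclusion $B\to A$ is a point-norm limit of isomorphisms.
\end{prop}
\begin{proof}
Fix $\epsilon>0$ and a finite subset $S_{1}$ of $\bigcup B_{n}$. After dropping initial terms, $S_{1}\subset B_{1}$. Choose increasing finite sets $R_{n}\subset A_{n}$ with dense union, with $R_{1}=\emptyset$. Put $\theta_{1}=\id$.

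Given $\theta_{n}\in\G(A_{n})$ and a finite $S_{n}\subset B_{n}$, the lifting property gives $\theta'\in\G(A_{n+1})$ close to $\theta_{n}$ on $S_{n}$. Apply the second hypothesis to $S_{n}$ and $\theta'^{-1}(R_{n+1})$, and put $\theta_{n+1}=\theta'\kappa$. We can thus arrange
\[
\Vert\theta_{n+1}(s)-\theta_{n}(s)\Vert<2^{-n}\epsilon,\qquad s\in S_{n},
\]
and find a finite $S_{n+1}\subset B_{n+1}$ containing $S_{n}$ such that each element of $R_{n+1}$ is within $2^{-n}$ of $\theta_{n+1}(S_{n+1})$. Enlarge the $S_{n}$ as we go so that their union is dense in $B$. The maps $\theta_{n}|_{B_{n}}$ converge to an embedding $B\to A$ with dense range, which moves $S_{1}$ by at most $\epsilon$.
\end{proof}

\section{The case of free groups.}

Let $T_{j}$, $j\geq1$, be copies of $C[-\pi,\pi]$ with normalized Lebesgue measure. Let $h_{j}\in T_{j}$ be the identity function and $a_{j}=e^{ih_{j}}$. Then $\tau(h_{j})=0$ and $a_{j}$ is a Haar unitary. For $J\subset\mathbb{N}$ put $Q_{J}=*_{j\in J}T_{j}$. A monotone change of variables identifies $Q_{\mathbb{N}}$ with $Q$.

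\subsection{A class of automorphisms.}

\begin{lem}\label{lem:extend}
Let $C\subset B$. Let $\alpha$ be an automorphism of $C*D$ which agrees on $C$ with $\Ad y$, for a unitary $y\in C*D$. Then $\alpha$ extends to an automorphism of $B*D$ which agrees with $\Ad y$ on $B$.
\end{lem}
\begin{proof}
Composing with $\Ad y^{*}$, we may assume $y=1$. Since
\[
W^{*}(B*D)=W^{*}(B)*_{W^{*}(C)}W^{*}(C*D),
\]
$\alpha$ extends by the identity on $W^{*}(B)$. The extension and its inverse both preserve $B*D$.
\end{proof}

Let $F$ be a free group of finite rank, possibly trivial. Let $J\subset\mathbb{N}$ be finite, and put $G=F*\langle a_{j}:j\in J\rangle$. A \emph{cocycle} is a map $b:G\to\mathbb{R}G$ with $b(gg')=b(g)+gb(g')$. Its values on a free basis can be prescribed arbitrarily.

Let $H\in D$ be self-adjoint with $\tau(H)=0$. For $\xi\in\mathbb{R}G$ put
\[
s(\xi)=\sum_{g}\xi(g)\,gHg^{-1}\in\Cr(G)*D.
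\]
The summands are free and centered, so Voiculescu's inequality \cite[Lemma 3.2]{V86} gives
\begin{equation}
\Vert s(\xi)\Vert\leq3\Vert H\Vert\,\Vert\xi\Vert_{2}.\label{eq:norm}
\end{equation}

\begin{lem}\label{lem:flow}
Let $b$ be a cocycle such that $b(a_{j})=(1-a_{j})\xi_{j}$ with $\xi_{j}\in\mathbb{R}G$, for each $j\in J$. Then there are automorphisms $\alpha_{t}$, $t\in\mathbb{R}$, of $\Cr(F)*Q_{J}*D$ which fix $D$ pointwise and satisfy $\alpha_{0}=\id$ and
\begin{equation}
\frac{d}{dt}\alpha_{t}(g)=i\,\alpha_{t}\big(s(b(g))\,g\big),\qquad g\in G.\label{eq:flow}
\end{equation}
On $\Cr(G)*D$ they form a one-parameter group.
\end{lem}
\begin{proof}
The formulas $\delta(g)=is(b(g))g$ and $\delta|_{D}=0$ define a $*$-derivation on the algebraic free product $\mathscr{P}$ of $\mathbb{C}G$ and $D$. We claim that $\tau\circ\delta=0$.

The algebras $D_{g}=gDg^{-1}$, $g\in G$, are free. Let $\mathscr{B}$ be the algebra they generate. Then $\mathscr{P}$ is the sum of the spaces $\mathscr{B}g$, each of which is $\delta$-invariant, and $\tau$ vanishes on $\mathscr{B}g$ for $g\neq e$. On $D_{g}$ we have $\delta=i[s(b(g)),\,\cdot\,]$. So, on any given element of $\mathscr{B}$, $\delta$ is a finite linear combination of derivations of the following form: $i[g'Hg'^{-1},\,\cdot\,]$ on one algebra $D_{g}$, and zero on the others. Such a derivation integrates to conjugation of the free factor $D_{g}$ by unitaries in $D_{g'}$. This preserves $\tau$, and the claim follows.

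For $x$ in a free basis of $G$, solve
\[
\dot{x}(t)=i\sum_{g}b(x)(g)\,g(t)Hg(t)^{-1}\,x(t),\qquad x(0)=x,
\]
where $g(t)$ is the word $g$ evaluated at the $x(t)$. This is a polynomial equation in the $x(t)$ and their adjoints, and it preserves unitarity. It therefore has a global real-analytic solution. For $p\in\mathscr{P}$, the corresponding evaluation $p(t)$ satisfies $\dot{p}(t)=(\delta p)(t)$. Hence all derivatives of $\tau(p(t))$ vanish at $0$, and $\tau(p(t))$ is constant. Thus $p\mapsto p(t)$ extends to an embedding $\alpha_{t}$ of $\Cr(G)*D$ into itself. Uniqueness of solutions gives $\alpha_{t}\alpha_{t'}=\alpha_{t+t'}$, so $\alpha_{t}$ is an automorphism.

Finally, define unitaries $y_{j}(t)$ by $\dot{y}_{j}=i\alpha_{t}(s(\xi_{j}))y_{j}$, $y_{j}(0)=1$. Both $\alpha_{t}(a_{j})$ and $y_{j}a_{j}y_{j}^{*}$ solve $\dot{Y}=i[\alpha_{t}(s(\xi_{j})),Y]$ with $Y(0)=a_{j}$, so they coincide. Lemma \ref{lem:extend} extends $\alpha_{t}$ to each $T_{j}$ in turn.
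\end{proof}

Let $w\in G$. Differentiating $\alpha_{t}(w)$, $e^{-itH}\alpha_{t}(w)$ and $\alpha_{t}(w)e^{-itH}$, and using (\ref{eq:norm}), we obtain
\begin{equation}
\begin{aligned}
\Vert\alpha_{1}(w)-w\Vert & \leq3\Vert H\Vert\,\Vert b(w)\Vert_{2},\\
\Vert\alpha_{1}(w)-e^{iH}w\Vert & \leq3\Vert H\Vert\,\Vert b(w)-\delta_{e}\Vert_{2},\\
\Vert\alpha_{1}(w)-we^{iH}\Vert & \leq3\Vert H\Vert\,\Vert b(w)-\delta_{w}\Vert_{2}.
\end{aligned}
\label{eq:est}
\end{equation}

\begin{lem}\label{lem:translate}
Fix $j$, and let $y\in F*\langle a_{l}:l\neq j\rangle$ have trivial image in $F_{\ab}$ when all $a_{l}$ are sent to $0$. For each $\epsilon>0$ there is an automorphism $\beta$ of $\Cr(F)*Q$ which fixes $\Cr(F)$ and all $T_{l}$, $l\neq j$, and satisfies $\Vert\beta(a_{j})-a_{j}y\Vert<\epsilon$.
\end{lem}
\begin{proof}
Put $D=\Cr(F)*Q_{\mathbb{N}\setminus\{j\}}$. We first show that $y$ is a finite product of unitaries $e^{iH}$ with $H\in D$ self-adjoint and $\tau(H)=0$. The word $y$ is a product of conjugates of the $a_{l}^{\pm1}$, which have this form, and of commutators $c=[f,f']$ in $F$.

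For a commutator we may assume that $F$ is non-abelian. Then $\Cr(F)$ has stable rank one \cite{DHR}, so a unitary with trivial $K_{1}$-class is a product of exponentials \cite{Rie}. Write $c=e^{iH_{1}}\cdots e^{iH_{r}}$. In $3\times3$ matrices, $\operatorname{diag}(c,1,1)$ is the commutator of $\operatorname{diag}(f,f^{-1},1)$ and $\operatorname{diag}(f',1,f'^{-1})$, both of which are homotopic to $1$. Hence the de la Harpe--Skandalis determinant \cite{HS} of $c$ vanishes. Since $\tau(K_{0}(\Cr(F)))=\mathbb{Z}$ by \cite{PV}, this says that $\sum\tau(H_{i})\in2\pi\mathbb{Z}$. We may therefore replace each $H_{i}$ by $H_{i}-\tau(H_{i})$.

By composing automorphisms that fix $D$, it now suffices to treat $y=e^{iH}$. The operator $1-a_{j}$ has dense range on $\ell^{2}(\langle a_{j}\rangle)$. Choose a real finitely supported $\xi$ with $(1-a_{j})\xi$ close to $\delta_{a_{j}}$. Apply Lemma \ref{lem:flow} with $G=\langle a_{j}\rangle$, and use the last line of (\ref{eq:est}).
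\end{proof}

\subsection{Compressed subgroups and admissible embeddings.}

We use the following theorem of Jaikin-Zapirain \cite{JZ}: \emph{a compressed subgroup $\Lambda$ of a finitely generated free group $F$ is $L^{2}$-independent}. If $w_{1},\dots,w_{k}$ and $x_{1},\dots,x_{n}$ are free bases of $\Lambda$ and $F$, the conclusion means that the Fox matrix $(\partial w_{i}/\partial x_{l})$ has von Neumann rank $k$. Equivalently, it has dense range as an operator $\ell^{2}(F)^{n}\to\ell^{2}(F)^{k}$. This operator is real and sends $(b(x_{l}))_{l}$ to $(b(w_{i}))_{i}$. Consequently,
\begin{equation}
\{(b(w_{1}),\dots,b(w_{k})):b:F\to\mathbb{R}F\text{ a cocycle}\}\text{ is dense in }\ell_{\mathbb{R}}^{2}(F)^{k}.\label{eq:dense}
\end{equation}

For a free group $F$ of finite rank put $\A(F)=\Cr(F)*Q$. Let $\G(F)=\G(\A(F))$ be the group generated by:
\begin{itemize}
\item[(a)] all automorphisms of $\A(F)$ that fix $\Cr(F)$ pointwise;
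\item[(b)] the automorphisms $\alpha_{t}$ of Lemma \ref{lem:flow} with $J=\emptyset$ and $D=Q$.
\end{itemize}
Both families are closed under inverses.

Call an embedding $\phi:\A(F)\to\A(F')$ \emph{admissible} if it has the lifting property and, for some injection $\pi:\mathbb{N}\to\mathbb{N}$,
\begin{equation}
\phi(h_{j})=h_{\pi(j)}\quad(j\in\mathbb{N}),\qquad\phi(F)\subset F'*\langle a_{j}:j\notin\pi(\mathbb{N})\rangle.\label{eq:adm}
\end{equation}
Sending all $a_{j}$ to $0$ gives a homomorphism $\phi_{*}:F_{\ab}\to F'_{\ab}$. A composition of admissible embeddings is admissible, and $(\psi\phi)_{*}=\psi_{*}\phi_{*}$.

Let $x_{1},\dots,x_{k}$ be a free basis of $F$, and let $z_{1},\dots,z_{k}\in F'$ be arbitrary. The elements $a_{i}z_{i}$, together with a basis of $F'$, form a basis of $F'*\langle a_{1},\dots,a_{k}\rangle$. Therefore
\[
\phi(x_{i})=a_{i}z_{i},\qquad\phi(h_{j})=h_{j+k}
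\]
defines an embedding $\A(F)\to\A(F')$, which we call \emph{standard}. Every homomorphism $F_{\ab}\to F'_{\ab}$ is induced by a standard embedding.

\begin{lem}\label{lem:lift}
Standard embeddings are admissible. If $F$ is a compressed subgroup of $F'$, then the inclusion $\A(F)\subset\A(F')$ is admissible.
\end{lem}
\begin{proof}
Let $\phi$ be either map. Condition (\ref{eq:adm}) is clear, so we check the lifting property on generators of $\G(F)$.

Let $\theta$ be of type (a). We have $\A(F')=B*\phi(Q)$, where $B=\Cr(F')*Q_{\mathbb{N}\setminus\pi(\mathbb{N})}$ contains $\phi(\Cr(F))$. By Lemma \ref{lem:extend}, $\phi\theta\phi^{-1}$ extends to an automorphism $\theta'$ fixing $B$. It is of type (a), and $\theta'\phi=\phi\theta$.

Now let $\alpha_{t}$ be of type (b), given by $b$ and $H\in Q$. Fix $\epsilon>0$. We find a cocycle $b'$ with
\[
\Vert b'(\phi(x_{i}))-\phi(b(x_{i}))\Vert_{2}<\epsilon,\qquad1\leq i\leq k.
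\]
For a compressed inclusion, such a cocycle on $F'$ exists by (\ref{eq:dense}). For a standard embedding, work on $F'*\langle a_{1},\dots,a_{k}\rangle$ and put $b'|_{F'}=0$, $b'(a_{i})=(1-a_{i})\xi_{i}$. Then $b'(a_{i}z_{i})=(1-a_{i})\xi_{i}$, and $1-a_{i}$ has dense range, so suitable $\xi_{i}$ exist.

Let $\alpha'_{t}$ be given by Lemma \ref{lem:flow} for $b'$, $D=\phi(Q)$ and $\phi(H)$. It is of type (b) in the first case and of type (a) in the second. The maps $\phi\alpha_{t}$ and $\alpha'_{t}\phi$ agree on $Q$. The tuple $U(t)=(\phi\alpha_{t}(x_{i}))_{i}$ solves $\dot{U}=V(U)$, where
\[
V_{l}(U)=i\sum_{g\in F}b(x_{l})(g)\,g(U)\phi(H)g(U)^{-1}\,U_{l}.
\]
By (\ref{eq:flow}) and (\ref{eq:norm}), the tuple $(\alpha'_{t}\phi(x_{i}))_{i}$ solves the same equation up to an error of norm at most $3\epsilon\Vert H\Vert$, with the same initial value. On unitary tuples, $V$ has a Lipschitz constant that depends only on $b$ and $H$. By Gronwall's inequality, for fixed $t$ the two tuples become arbitrarily close as $\epsilon\to0$. Thus $\phi\alpha_{t}\sim\phi$.
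\end{proof}

\subsection{Uniqueness of admissible embeddings.}

\begin{lem}\label{lem:unique}
If $\phi,\psi:\A(F)\to\A(F')$ are admissible and $\phi_{*}=\psi_{*}$, then $\phi\sim\psi$.
\end{lem}
\begin{proof}
Let $\pi$ and $\sigma$ be the index maps of $\phi$ and $\psi$. Fix $N$. It suffices to approximate $\psi$ by maps $\theta\phi$, $\theta\in\G(F')$, on the set $S=\{x_{1},\dots,x_{k},h_{1},\dots,h_{N}\}$.

Let $\theta_{0}$ be the automorphism of $\A(F)$ that fixes $Q$ and sends each $x_{i}$ to $a_{N+i}x_{i}$. By (\ref{eq:est}) it is a product of $k$ automorphisms of type (b): for the $i$-th one take $H=h_{N+i}$, $b(x_{i})=\delta_{e}$, and $b(x_{l})=0$ for $l\neq i$. The lifting property gives $\phi\sim\phi\theta_{0}$ and $\psi\sim\psi\theta_{0}$. So it is enough to compare $\phi\theta_{0}$ and $\psi\theta_{0}$ on $S$.

Choose a permutation of $\mathbb{N}$ that sends $\pi(j)$ to $\sigma(j)$ for all $j\leq N+k$. Let $\rho$ be the automorphism of type (a) which permutes the $T_{j}$ accordingly. Then $\rho\phi\theta_{0}$ and $\psi\theta_{0}$ agree on $h_{1},\dots,h_{N}$, while
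\[
\rho\phi\theta_{0}(x_{i})=a_{\sigma(N+i)}\,\rho\phi(x_{i}),\qquad\psi\theta_{0}(x_{i})=a_{\sigma(N+i)}\,\psi(x_{i}).
\]
By (\ref{eq:adm}), the words $\rho\phi(x_{i})$ and $\psi(x_{i})$ involve none of the letters $a_{\sigma(j)}$, $j\leq N+k$. Since $\phi_{*}=\psi_{*}$, the word $y_{i}=\psi(x_{i})\,\rho\phi(x_{i})^{-1}$ has trivial image in $F'_{\ab}$.

Lemma \ref{lem:translate} gives automorphisms $\beta_{i}$ of type (a) which send $a_{\sigma(N+i)}$ arbitrarily close to $a_{\sigma(N+i)}y_{i}$ and fix every free factor other than $T_{\sigma(N+i)}$. Then $\beta_{1}\cdots\beta_{k}\rho\phi\theta_{0}$ is arbitrarily close to $\psi\theta_{0}$ on $S$.
\end{proof}

\subsection{Choosing a long word.}\label{sub:long}

In this subsection $F$ has basis $x_{1},\dots,x_{k}$ with $k\geq2$.

\begin{lem}\label{lem:word}
For every $\epsilon>0$ there are $w\in[F,F]$ and a cocycle $b:F\to\mathbb{R}F$ such that $\Vert b(x_{i})\Vert_{2}<\epsilon$ for all $i$ and $\Vert b(w)-\delta_{e}\Vert_{2}<\epsilon$.
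\end{lem}
\begin{proof}
Write $x=x_{1}$ and $y=x_{2}$. For $m\geq2$ and $1\leq l\leq m$ put
\[
z_{l}=xy^{m^{l+1}-m^{l}},\qquad p_{l}=z_{1}\cdots z_{l-1},\qquad S_{m}=p_{1}+\cdots+p_{m}.
\]
We claim that $m^{-1}S_{m}S_{m}^{*}$ converges in distribution to the free Poisson law of parameter $1$.

The moment $\tau((S_{m}S_{m}^{*})^{r})$ counts the solutions of
\begin{equation}
p_{i_{1}}p_{j_{1}}^{-1}\cdots p_{i_{r}}p_{j_{r}}^{-1}=e.\label{eq:count}
\end{equation}
The exponent sum of $y$ in $p_{l}$ is $m^{l}-m$. So, if $m>r$, a solution has the same multiset of indices $i$ as of indices $j$. Hence only $O(m^{r-1})$ solutions use fewer than $r$ distinct indices, or use two consecutive indices.

Consider indices $l_{1}<\cdots<l_{r}$ with gaps at least $2$. Each word $Z_{q}=p_{l_{q}}^{-1}p_{l_{q+1}}$ is a product of at least two $z_{l}$'s, and different $Z_{q}$ use different ones. The exponents of $y$ in the $z_{l}$ are positive and distinct. Therefore, in a reduced word in the $Z_{q}^{\pm1}$, the second letter $x$ of each $Z_{q}$ is never cancelled. Thus the $Z_{q}$ are free, and so are the elements $p_{l_{1}}^{-1}p_{l_{q}}$, $q\geq2$. Conjugating (\ref{eq:count}) by $p_{l_{1}}^{-1}$, we see that it holds for these indices exactly when it holds with free generators in place of the $p_{l}$. Up to $O(m^{r-1})$, the moment is thus that of a sum of $m$ free Haar unitaries. The free central limit theorem proves the claim.

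Put $T=S_{m}(1-x)$ and fix $\eta>0$. Neither the free Poisson law nor the law of $|1-x|$ has an atom at $0$. So there is $d>0$ such that, for large $m$, the spectral projections $1_{[0,d\sqrt{m}]}(|S_{m}|)$ and $1_{[0,d]}(|1-x|)$ have trace less than $\eta^{2}/2$. Then $T$ is bounded below by $d^{2}\sqrt{m}$ on a submodule of codimension less than $\eta^{2}$. Hence $P=1_{[d^{4}m,\infty)}(TT^{*})$ has trace greater than $1-\eta^{2}$. The vector $\xi=T^{*}(TT^{*})^{-1}P\delta_{e}$ is real and satisfies
\[
\Vert\xi\Vert_{2}\leq d^{-2}m^{-1/2},\qquad\Vert T\xi-\delta_{e}\Vert_{2}<\eta.
\]
For $m$ large, a finitely supported approximation gives $\xi\in\mathbb{R}F$ with $\Vert\xi\Vert_{2}<\eta$ and $\Vert T\xi-\delta_{e}\Vert_{2}<\eta$.

Let $b(x)=(1-x)\xi$ and $b(x_{i})=0$ for $i\geq2$. Put $w=z_{1}\cdots z_{m}\,y^{m-m^{m+1}}x^{-m}$, which lies in $[F,F]$. Then $b(z_{1}\cdots z_{m})=T\xi$ and $b(x^{-m})=(1-x^{-m})\xi$. So $\Vert b(w)-\delta_{e}\Vert_{2}<3\eta$, and $\eta=\epsilon/3$ works.
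\end{proof}

\begin{lem}\label{lem:capture}
For all finite $S\subset\Cr(F)$, $R\subset\A(F)$ and all $\epsilon>0$, there is $\kappa\in\G(F)$ with $\Vert\kappa(s)-s\Vert<\epsilon$ for $s\in S$ and $\operatorname{dist}(r,\kappa(\Cr(F)))<\epsilon$ for $r\in R$.
\end{lem}
\begin{proof}
In this proof $\approx$ denotes an approximation in norm whose error can be made as small as we wish.

Let $J\subset\mathbb{N}$ be infinite and $j\in J$. We first find $\kappa\in\G(F)$ and $c\in\Cr(F)$, $\Vert c\Vert\leq\pi$, such that $\kappa$ fixes $Q_{\mathbb{N}\setminus J}$, $\kappa(x_{i})\approx x_{i}$ for all $i$, and $\kappa(c)\approx h_{j}$.

Take $w$ and $b$ from Lemma \ref{lem:word}, and let $\alpha$ be the time-one map of type (b) for $H=h_{j}$. By (\ref{eq:est}), $\alpha(x_{i})\approx x_{i}$ and $\alpha(w)\approx a_{j}w$. Lemma \ref{lem:translate} gives $\beta$ of type (a) with $\beta(a_{j})\approx a_{j}w^{-1}$. Hence $\beta\alpha(w)\approx a_{j}$.

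Define $f(e^{it})=2|t|-\pi$ for $|t|\leq\pi$. Both $f(a_{j})$ and $h_{j}$ are uniformly distributed on $[-\pi,\pi]$. The algebra $Q_{J}$ is simple and exact, has a unique trace, and has stable rank one and strict comparison \cite{DHR}, \cite[\S6.3]{Rob}. By strict comparison, $(f(a_{j})-t)_{+}$ and $(h_{j}-t)_{+}$ are Cuntz equivalent for all $t\geq-\pi$. In stable rank one this implies approximate unitary equivalence of $f(a_{j})$ and $h_{j}$ \cite{CE}. So $uf(a_{j})u^{*}\approx h_{j}$ for a unitary $u\in Q_{J}$. Let $\gamma$ be $\Ad u$ on $Q_{J}$ and the identity on the remaining free factors. Then $\kappa=\gamma\beta\alpha$ and $c=f(w)$ have the required properties.

Now fix $N$ and choose disjoint infinite sets $J_{1},\dots,J_{N}$ with $j\in J_{j}$. Construct $\kappa_{j}$ and $c_{j}$ as above, in order, so that $\kappa_{j}$ also almost fixes $c_{1},\dots,c_{j-1}$. Since $\kappa_{1},\dots,\kappa_{j-1}$ fix $h_{j}$, the product $\kappa=\kappa_{1}\cdots\kappa_{N}$ satisfies $\kappa(x_{i})\approx x_{i}$ and $\kappa(c_{j})\approx h_{j}$ for all $j\leq N$. The lemma follows by first approximating the elements of $S$ and $R$ by $*$-polynomials in the $x_{i}$, and in the $x_{i}$ and $h_{j}$, respectively.
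\end{proof}

\subsection{Verification of the hypotheses of Propositions \ref{prop:compare} and \ref{prop:absorb}.}

\begin{thm}\label{thm:stable}
Let $\Gamma$ and $\Gamma'$ be countable locally free groups, possibly abelian or trivial.
\begin{itemize}
\item[(i)] If $\Gamma_{\ab}\cong\Gamma'_{\ab}$, then $\Cr(\Gamma)*Q\cong\Cr(\Gamma')*Q$.
\item[(ii)] $W^{*}(\Cr(\Gamma)*Q)\cong L(\mathbb{F}_{\infty})$.
\item[(iii)] If $\Gamma$ is non-abelian, the inclusion $\Cr(\Gamma)\to\Cr(\Gamma)*Q$ is a point-norm limit of isomorphisms.
\end{itemize}
All of these isomorphisms preserve the traces.
\end{thm}
\begin{proof}
Enumerate $\Gamma$. Let $F_{n}$ have minimal rank among the finitely generated subgroups that contain $F_{n-1}$ and the first $n$ elements. Then $F_{n}$ is compressed in $F_{m}$ for all $m>n$. By Lemma \ref{lem:lift}, $\Cr(\Gamma)*Q$ is the limit of the algebras $\A(F_{n})$ along admissible inclusions. By Lemma \ref{lem:unique} and Proposition \ref{prop:compare}, the limit is unchanged if we replace these inclusions by any admissible embeddings that induce the same maps $(F_{n})_{\ab}\to(F_{n+1})_{\ab}$.

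(i) Choose a chain $F'_{n}$ for $\Gamma'$ in the same way. The groups $(F_{n})_{\ab}$ and $(F'_{n})_{\ab}$ are finitely generated and free abelian, and their direct limits are isomorphic. After passing to subsequences, there are therefore homomorphisms
\[
(F_{n})_{\ab}\to(F'_{n})_{\ab}\to(F_{n+1})_{\ab}
\]
whose consecutive compositions are the maps induced by the two chains. Realize them by standard embeddings $\phi_{n}:\A(F_{n})\to\A(F'_{n})$ and $\psi_{n}:\A(F'_{n})\to\A(F_{n+1})$. Then
\[
\Cr(\Gamma)*Q\cong\varinjlim(\A(F_{n}),\psi_{n}\phi_{n})\cong\varinjlim(\A(F'_{n}),\phi_{n+1}\psi_{n})\cong\Cr(\Gamma')*Q.
\]

(ii) Replace each inclusion by a standard embedding. Since $W^{*}(h_{j})=W^{*}(a_{j})$, we have $W^{*}(\A(F_{n}))=L(E_{n})$ with $E_{n}=F_{n}*\langle a_{1},a_{2},\dots\rangle$. A standard embedding is induced by an isomorphism of $E_{n}$ onto a free factor of $E_{n+1}$. The direct limit of the $E_{n}$ is thus free of countably infinite rank.

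(iii) After dropping initial terms, every $F_{n}$ has rank at least $2$. Lemmas \ref{lem:lift} and \ref{lem:capture} give the two hypotheses of Proposition \ref{prop:absorb}, with $B_{n}=\Cr(F_{n})$ and $A_{n}=\A(F_{n})$.
\end{proof}

\section{Consequences for subgroups of free groups.}

Let $\Lambda\subset F$ be as in Theorem \ref{thm:subgroups}. We will use the following observation, in either the norm or the $\Vert\cdot\Vert_{2}$ setting.

\begin{lem}\label{lem:cancel}
If $\A(\Lambda)\to\A(F)$ is a point-norm limit of isomorphisms, then so is $\Cr(\Lambda)\to\Cr(F)$. The same holds for the von Neumann closures and pointwise $\Vert\cdot\Vert_{2}$-limits.
\end{lem}
\begin{proof}
Fix a finite $S\subset\Cr(\Lambda)$. By the hypothesis and Theorem \ref{thm:stable}(iii), there are isomorphisms $\Psi:\Cr(\Lambda)\to\A(F)$ and $\Phi:\Cr(F)\to\A(F)$ which both almost fix $S$. Then $\Vert\Phi^{-1}\Psi(s)-s\Vert=\Vert\Psi(s)-\Phi(s)\Vert$ is small for $s\in S$. The von Neumann case is the same.
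\end{proof}

\subsection{Von Neumann algebras and word equations.}

\begin{proof}[Proof of Theorem \ref{thm:subgroups}]
(1)$\Rightarrow$(2). By Lemmas \ref{lem:lift} and \ref{lem:unique}, the inclusion $\A(\Lambda)\to\A(F)$ is a point-norm limit of maps $\theta\phi$, where $\theta$ is an automorphism and $\phi$ is standard. On the von Neumann closures, $\phi$ is induced by the inclusion of a free factor of infinite rank into a countable free group. This inclusion is a pointwise limit of group isomorphisms: keep a large finite part of a basis of the free factor, and map the rest bijectively onto the remaining basis elements of the larger group. Now apply Lemma \ref{lem:cancel}.

(2)$\Rightarrow$(3). Formulas are preserved by isomorphisms and are $\Vert\cdot\Vert_{2}$-continuous on bounded sets.

(3)$\Rightarrow$(4). The equations $w_{i}(Y)=w_{i}$, $1\leq i\leq k$, have a unitary solution $Y$ in $L(F)$. By (3), they have unitary solutions in $L(\Lambda)$ up to any error $\epsilon$ in $\Vert\cdot\Vert_{2}$. We may take $Y_{l}=\exp(iP_{l}(w_{1},\dots,w_{k}))$ with self-adjoint $*$-polynomials $P_{l}$. Put $X_{l}=\exp(iP_{l}(U_{1},\dots,U_{k}))$. By asymptotic freeness \cite{V91}, $\Vert w_{i}(X)-U_{i}\Vert_{2}<2\epsilon$ with probability tending to $1$.

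(4)$\Rightarrow$(1). Suppose that $\Lambda\subset K\subset F$ with $K$ of rank $m<k$. Then every tuple $(w_{i}(X))_{i}$ lies in the range of a word map $U(N)^{m}\to U(N)^{k}$. This map has a Lipschitz constant $L$ for $\Vert\cdot\Vert_{2}$ that is independent of $N$. For a universal constant $C$, the group $U(N)$ has an $\epsilon$-net with at most $(C/\epsilon)^{N^{2}}$ points, and a ball of radius $r$ has Haar measure at most $(Cr)^{N^{2}}$ (see \cite{Sz}). So the $\epsilon$-neighborhood of the range has measure at most
\[
(C/\epsilon)^{mN^{2}}\,\big(C(L+1)\epsilon\big)^{kN^{2}}.
\]
For small $\epsilon$ this tends to $0$, which contradicts (4).
\end{proof}

\subsection{Reduced $C^{*}$-algebras.}

In the operator norm, the only obstruction is homological.

\begin{thm}
Let $\Lambda$ be a non-abelian finitely generated subgroup of a free group $F$ of finite rank. The inclusion $\Cr(\Lambda)\to\Cr(F)$ is a point-norm limit of isomorphisms if and only if $\Lambda_{\ab}\to F_{\ab}$ is bijective.
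\end{thm}
\begin{proof}
An isomorphism that is close to the inclusion on a basis of $\Lambda$ induces the same map on $K_{1}$. So the condition is necessary.

Conversely, suppose that $\Lambda_{\ab}\to F_{\ab}$ is bijective. Every intermediate subgroup maps onto $F_{\ab}$, so $\Lambda$ is compressed. Since $\operatorname{Aut}(\mathbb{F}_{n})\to GL_{n}(\mathbb{Z})$ is onto, some group isomorphism $\Lambda\to F$ induces the same map on abelianizations as the inclusion. It gives an admissible isomorphism $\A(\Lambda)\to\A(F)$. By Lemma \ref{lem:unique}, the inclusion $\A(\Lambda)\to\A(F)$ is a limit of isomorphisms, and Lemma \ref{lem:cancel} applies.
\end{proof}

\end{document}
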